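\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cZ}{{\mathcal Z}}

\begin{document}

\title{Theta webs and the multiplicity problem\\ for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $(n-1)(n-2)/2$ theta webs on a pair of pants commute and have one--dimensional joint eigenspaces in every tensor product multiplicity space of $U_q({\mathfrak{sl}}_n)$. This holds for every $q$ which is not a root of unity, and in the fusion categories of all levels. For positive $q$ it solves the missing label problem in all ranks. At roots of unity it gives a complete system of commuting operators on the state spaces of the $SU(n)$ Witten--Reshetikhin--Turaev theory. The joint eigenvalues correspond to rational curves in a Grassmannian subject to three Schubert conditions.
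\end{abstract}

\section*{Introduction}

Let $V_\lambda$, $V_\nu$, $V_\mu$ be irreducible finite--dimensional representations of ${\mathfrak{sl}}_n$, and let $N_{\lambda\nu}^\mu=\Hom(V_\mu,V_\lambda\otimes V_\nu)$ be the multiplicity space. For $n\geq3$ its dimension can be arbitrarily large, while all Casimir operators act on it by scalars. The {\em multiplicity problem}, or {\em missing label problem}, asks for commuting invariant operators, given by formulas independent of the representations, whose joint eigenspaces in every $N_{\lambda\nu}^\mu$ are lines. We call such a system of operators {\em complete}. The expected number of operators is $(n-1)(n-2)/2$, half the dimension of the classical phase space.

For the Lie algebra the answer is known. For $n=3$ one cubic operator suffices \cite{PST,CPV}. For arbitrary $n$ a theorem of Mukhin, Tarasov and Varchenko \cite{MTV} shows that the higher Hamiltonians of the Gaudin model form a complete system.

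For the quantum group $U_q({\mathfrak{sl}}_n)$ the problem has a topological meaning. A pants decomposition of a surface splits its Witten--Reshetikhin--Turaev state space into tensor products of multiplicity spaces. For $n=2$ these have dimension at most one, and the Wilson loops along the cutting curves form a complete system; its classical counterpart is the integrable system studied in \cite{JW}. For $n\geq3$ further operators are needed inside each pair of pants. Natural candidates are the webs in the shape of the letter $\theta$, coloured by exterior powers of the vector representation. They were proposed, under the name of pants networks, by Coman, Gabella and Teschner \cite{CGT}, who studied them in low rank. Their classical limits are the coefficients of $\det(1+xA+yB)$, where $A$ and $B$ are two boundary holonomies. These are the Hamiltonians of the dimer integrable system found by Kenyon and Ovenhouse \cite{KO} on the character variety of a pair of pants. Bases of three--point conformal blocks have been constructed by other means \cite{Be,Fei}, but we know of no complete system of operators for the quantum group and general $n$. Deformation from $q=1$ can prove completeness only outside an exceptional set of values of $q$, which depends on $\lambda,\nu,\mu$. It says nothing about a prescribed $q$ or a prescribed level.

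We prove that the theta webs form a complete system, with no exceptions (theorem \ref{main}). More precisely, each multiplicity space is the regular representation of the commutative algebra which they generate. We also identify their joint eigenvalues with the rational curves in a Grassmannian meeting three explicit Schubert cells (theorem \ref{spectrum}). This is a spectral version of the known equality between fusion coefficients and Gromov--Witten invariants \cite{Wi,Be}, which we do not use.

Two consequences follow. For positive $q\neq1$ the theta operators are self--adjoint, so they split every tensor product $V_\lambda\otimes V_\nu$ into orthogonal irreducible summands (corollary \ref{real}). At roots of unity, together with the cutting curves, they form a complete system on the state space of a closed surface (corollary \ref{wrt}). For non--real $q$ we do not prove that the operators are diagonalizable.

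From \cite{MTV} we take the idea of replacing a representation by vector representations placed at moving points, and of comparing the resulting algebra with functions on a Schubert cell. Our operators $\beta^\sigma$ are $q$--analogues of the universal Pl\"ucker coordinates of Karp and Purbhoo \cite{KP}; see also \cite{AKLTZ}. The comparison of graded characters used in \cite{MTV} is replaced by a local argument, which also works in the fusion categories. We move only one of the two tensor factors. The spectrum of the algebra is then smooth at the relevant points, and the module is reflexive of rank one, hence locally free.

\section{Theta operators and transfer matrices}

In this section we define the theta operators, state the main theorem, and include the operators in a commuting family depending on parameters.

Let $n\geq2$, $q\in\C^*$ and $t=q^2$. It is convenient to work with ${\mathfrak{gl}}_n$. We treat two cases simultaneously.
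\begin{itemize}
\item[(G)] $q$ is not a root of unity, $\cC$ is the category of finite--dimensional $U_q({\mathfrak{gl}}_n)$--modules of type 1, and $P$ is the set of all $\kappa=(\kappa_1\geq\ldots\geq\kappa_n)\in{\mathbb Z}^n$.
\item[(R)] $t$ is a root of unity of order $\ell>n$, $\cC$ is the category of tilting modules modulo negligible morphisms, and $P$ consists of those $\kappa$ for which $\kappa_1-\kappa_n\leq\ell-n$.
\end{itemize}
Put $|\kappa|=\sum\kappa_i$, $\hat\kappa_i=\kappa_i+n-i$ and $\kappa^*=(-\kappa_n,\ldots,-\kappa_1)$. We call $\kappa$ a partition if $\kappa_n\geq0$. We write $\tau\supset\kappa$ if $\tau_i\geq\kappa_i$ for all $i$. The boxes of $\tau/\kappa$ are then the pairs $(i,j)$ with $\kappa_i<j\leq\tau_i$, and $j-i$ is the content of the box. Put
\[
w_{\tau/\kappa}(u)=\prod_{(i,j)\in\tau/\kappa}(1+ut^{j-i}),\qquad w_\tau=w_{\tau/0}.
\]

In both cases $\cC$ is a semisimple ribbon category. Let $R_{X,Y}:X\otimes Y\to Y\otimes X$ be the braiding, $M_{X,Y}=R_{Y,X}R_{X,Y}$ the monodromy, and $\tr_W:\End(W\otimes X)\to\End(X)$ the partial quantum trace. Identity tensor factors will usually be omitted. We use the following standard facts \cite{AP,BK,We}.
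\begin{itemize}
\item[(a)] The simple objects are $V_\kappa$, $\kappa\in P$, and $V_\kappa^*=V_{\kappa^*}$. For the vector representation $V$ one has $R_{V,V}-R_{V,V}^{-1}=q-q^{-1}$. The algebra $\End(V^{\otimes m})$ is generated by the braidings $g_1,\ldots,g_{m-1}$ of adjacent factors.
\item[(b)] $V_\kappa\otimes V$ is the sum, without multiplicities, of the $V_\tau$ such that $\tau\in P$ and $\tau/\kappa$ is one box. If $c$ is the content of this box, $M_{V_\kappa,V}$ acts on $V_\tau$ by $t^c$.
\item[(c)] $\tr_{V_\kappa}M_{V_\kappa,V_\sigma}=q^{-(n-1)|\kappa|}s_\kappa(t^{\hat\sigma_1},\ldots,t^{\hat\sigma_n})$, where $s_\kappa$ is the Schur function.
\end{itemize}
By (b), $\Hom(V_\tau,V_\kappa\otimes V^{\otimes p})$ has a basis indexed by the paths from $\kappa$ to $\tau$ in $P$ which add one box at each of $p$ steps. Every partition in $P$ can be reached from $0$ by filling it column by column.

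For $f\in\End(W\otimes Y)$ and an object $X$ put
\[
\langle f\rangle=\tr_W\big((R_{X,W}\otimes1_Y)(1_X\otimes f)(R_{W,X}\otimes1_Y)\big)\in\End(X\otimes Y).
\]
This endomorphism is natural in $X$. For $k\leq n$ let $A_k\in\End(V^{\otimes k})$ be the projector onto the exterior power $V_{(1^k)}$.

\begin{definition}
Let $a,b\geq0$ and $k=a+b\leq n$. The theta operator on $X\otimes Y$ is $\Theta_{ab}=\langle\theta_{ab}\rangle$, where $W=V^{\otimes k}$ and
\[
\theta_{ab}=(A_k\otimes1_Y)(1_{V^{\otimes a}}\otimes M_{V^{\otimes b},Y})(A_k\otimes1_Y).
\]
\end{definition}
Thus $V_{(1^k)}$ splits into $V_{(1^a)}$, which goes around $X$, and $V_{(1^b)}$, which goes around both $X$ and $Y$. This is a theta web in the disc punctured by $X$ and $Y$.

The operators $\Theta_{ab}$ act on $N_{\lambda\nu}^\mu=\Hom_\cC(V_\mu,V_\lambda\otimes V_\nu)$. For $b=0$ or $a=0$ they are loops around $V_\lambda$ or $V_\mu$, hence scalars. For $a+b=n$ they are scalars because $V_{(1^n)}\otimes V_\nu$ is simple. There remain $(n-1)(n-2)/2$ operators. Passing to ${\mathfrak{sl}}_n$ only rescales the braidings, so it multiplies each of them by a nonzero number.

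\begin{theorem}\label{main}
Assume (G) or (R), and let $N_{\lambda\nu}^\mu\neq0$. The algebra $\cA\subset\End(N_{\lambda\nu}^\mu)$ generated by the operators $\Theta_{ab}$ is commutative. Both $N_{\lambda\nu}^\mu$ and its dual are free $\cA$--modules of rank one. In particular, $\cA$ is a maximal commutative subalgebra, and every joint eigenspace of the $\Theta_{ab}$ is one--dimensional.
\end{theorem}

The proof is given in section 2. We prepare it by studying the transfer matrices of a closed spin chain with quantum group symmetry (compare \cite{KZ}).

Let $u,z_1,\ldots,z_m$ be parameters, and let $\cL_j=z_jR_{V,W}^{-1}+uR_{W,V}$ carry an object $W$ across the $j$--th factor of $V^{\otimes m}$. Put
\begin{equation}\label{mon}
{\mathbb M}_W=R_{V^{\otimes m},W}\,\cL_m\cdots\cL_1\in\End(W\otimes V^{\otimes m}),\qquad
T_\kappa(u)=\tr_{V_\kappa}{\mathbb M}_{V_\kappa}.
\end{equation}
In particular, $T_0(u)=\prod_j(z_j+u)$.

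We need two other expressions for ${\mathbb M}_W$. Let $J_j=M_{V^{\otimes(j-1)},V}$ and $D_j=M_{W\otimes V^{\otimes(j-1)},V}$. The $D_j$ commute with each other, and $D_j$ commutes with $J_i$ for $i<j$. For $I\subset\{1,\ldots,m\}$ let $b_I$ be the positive permutation braid which moves the strands of $I$ to the left, preserving the order in $I$ and in its complement. Put $z_{\bar I}=\prod_{j\notin I}z_j$. Then
\begin{align}
{\mathbb M}_W&=(z_m+uJ_m^{-1}D_m)\cdots(z_1+uJ_1^{-1}D_1),\label{jm}\\
{\mathbb M}_W&=\sum_Iz_{\bar I}\,u^{|I|}\,b_I^{-1}M_{W,V^{\otimes|I|}}\,b_I.\label{loops}
\end{align}
Indeed, $J_j^{-1}D_j=R_{V^{\otimes(j-1)},W}M_{W,V}R_{V^{\otimes(j-1)},W}^{-1}$ by the braid relations, and (\ref{jm}) follows by induction on $m$. To get (\ref{loops}), expand (\ref{mon}). In the term which contains $R_{W,V}$ exactly at the places $j\in I$, the strands outside $I$ pass twice on the same side of $W$, and can be pulled out to the right.

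For a partition $\sigma\in P$ let $e_\sigma\in\End(V^{\otimes|\sigma|})$ be the projector onto the isotypic component of $V_\sigma$. The number $\Delta_\sigma=\prod_{i<j}(t^{\hat\sigma_i}-t^{\hat\sigma_j})$ is nonzero. Define
\begin{equation}\label{beta}
\beta^\sigma=\frac1{\Delta_\sigma}\sum_{|I|=|\sigma|}z_{\bar I}\,b_I^{-1}e_\sigma b_I,\qquad
F(x_1,\ldots,x_n)=\sum_\sigma\beta^\sigma\det\big(x_i^{\hat\sigma_j}\big).
\end{equation}
By (\ref{loops}), (c) and the Weyl character formula,
\begin{equation}\label{FT}
F(ut^{\hat\kappa_1},\ldots,ut^{\hat\kappa_n})=q^{(n-1)|\kappa|}u^{n(n-1)/2}\,T_\kappa(u),\qquad\kappa\in P.
\end{equation}

In case (G) we now fix any integer $\ell\geq m+n$. In both cases let $E$ be the space of polynomials in $x$ of degree less than $\ell$. Write $\hat\sigma_j=\ell d_j+h_j$ with $0\leq h_j<\ell$, and put
\[
d(\sigma)=\sum_jd_j,\qquad x^{[\sigma]}=x^{h_1}\wedge\ldots\wedge x^{h_n}\in\Lambda^nE,\qquad
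\phi(s)=\sum_\sigma\beta^\sigma s^{d(\sigma)}x^{[\sigma]}.
\]
In case (G) the vector $\phi$ does not depend on $s$. The numbers $\hat\sigma_j$ lie among $\ell$ consecutive integers, so they are determined by their sum and the set of their residues. Therefore the monomials $s^{d(\sigma)}x^{[\sigma]}$ are linearly independent.

Let $u\neq0$, and let $j$ run over $\ell$ consecutive integers. The evaluations at the points $ut^j$ form a basis of $E^*$, and the corresponding coordinates of $\phi(u^\ell)$ are the values $F(ut^{j_1},\ldots,ut^{j_n})$. Hence the operators $T_\kappa(u)$ and the operators $\beta^\sigma$ have the same linear span.

\begin{proposition}\label{plucker}
The operators $\beta^\sigma$ commute, and $\phi(s)$ satisfies the Pl\"ucker relations of the Grassmannian $Gr(n,E)$ identically in $s$.
\end{proposition}
This is a form of the determinant formula for transfer matrices \cite{BR}. We prove it in the Appendix.

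The next lemma is a version of the fusion procedure \cite{Ch}. For $\kappa\in P$ and a partition $\nu\in P$ let $\Pi_{\kappa,\nu}(u)$ be the endomorphism of $V_\kappa\otimes V_\nu$ which acts on the isotypic component of $V_\tau$ by the scalar $w_{\tau/\kappa}(u)$.

\begin{lemma}\label{fusion}
Let $\pi:V^{\otimes p}\to V_\nu$ be the projection defined by a path from $0$ to $\nu$ with contents $c_1,\ldots,c_p$. For $m=p$ and $z_j=t^{-c_j}$ one has
\[
(1\otimes\pi)\,{\mathbb M}_{V_\kappa}=z_1\cdots z_p\,\Pi_{\kappa,\nu}(u)\,(1\otimes\pi).
\]
\end{lemma}

{\em Proof.} By (b), $\pi J_j=t^{c_j}\pi$. In (\ref{jm}) move the operators $J_p^{-1},J_{p-1}^{-1},\ldots$ successively to the left until they meet $\pi$. This gives $z_1\cdots z_p(1\otimes\pi)\prod_j(1+uD_j)$. By (b) again, the last product acts on the isotypic component of $V_\tau$ in $V_\kappa\otimes V^{\otimes p}$ by $w_{\tau/\kappa}(u)$. $\Box$

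\medskip
Now let $\lambda,\nu,\mu$ be as in theorem \ref{main}. Tensoring $V_\lambda$ or $V_\nu$ with a power of $V_{(1^n)}$ multiplies each $\Theta_{ab}$ by a nonzero number. So we may and shall assume that $\lambda_n=\nu_n=0$. Put $r=|\lambda|$, $p=|\nu|$ and $m=r+p=|\mu|$. Note that $\hat\lambda_1<\ell$ and $\hat\nu_1<\ell$.

From now on $z_{r+j}=t^{-c_j}$ as in lemma \ref{fusion}, and $z=(z_1,\ldots,z_r)$ remains variable. By the lemma, the transfer matrices, and hence the $\beta^\sigma$, descend to the quotient $V^{\otimes r}\otimes V_\nu$ of $V^{\otimes m}$. On this quotient
\begin{equation}\label{fused}
T_\kappa(u)=C\tr_{V_\kappa}\big(R_{V^{\otimes r},V_\kappa}\,\Pi_{\kappa,\nu}(u)\,\cL_r\cdots\cL_1\big),\qquad
T_\kappa(u)|_{z=0}=Cu^r\langle\Pi_{\kappa,\nu}(u)\rangle,
\end{equation}
where $C=z_{r+1}\cdots z_m$. By naturality, the operators $\beta^\sigma|_{z=0}$ act on $N_{\alpha\nu}^\mu$ for every partition $\alpha\in P$ of size $r$. At $z=0$ only the sets $I\supset\{1,\ldots,r\}$ contribute to (\ref{beta}). Therefore
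\begin{equation}\label{zero}
\mbox{on $N_{\alpha\nu}^\mu$:}\quad\beta^\alpha\mbox{ is a nonzero scalar},\qquad\beta^\sigma=0\mbox{ unless }\sigma\supset\alpha.
\end{equation}

\begin{lemma}\label{generate}
The operators $\beta^\sigma|_{z=0}$ on $N_{\lambda\nu}^\mu$ generate the algebra $\cA$. In particular, $\cA$ is commutative.
\end{lemma}

{\em Proof.} Apply lemma \ref{fusion} to the partition $(1^k)$, with $V_\nu$ in the role of $V_\kappa$. The parameters are then $1,t,\ldots,t^{k-1}$. Braids act on the image of $A_k$ by scalars, so (\ref{loops}) and the $q$--binomial theorem give
\[
\Pi_{\nu,(1^k)}(u)=\sum_{a+b=k}\gamma_{ab}\,u^b\,A_kM_{V_\nu,V^{\otimes b}}A_k,\qquad
\gamma_{ab}=t^{\binom a2-\binom k2}\prod_{i=1}^a\frac{1-t^{b+i}}{1-t^i}.
\]
Here $\gamma_{ab}\neq0$ since $k\leq n$. Conjugate this identity by $R_{V^{\otimes k},V_\nu}$. The operator $M_{V_\nu,V^{\otimes b}}\otimes1$ becomes $1\otimes M_{V^{\otimes b},V_\nu}$ conjugated by $R_{V^{\otimes a},V^{\otimes b}}$, and the latter conjugation is absorbed by the projectors $A_k$. So the r.h.s.\ becomes $\sum\gamma_{ab}u^b\theta_{ab}$. The l.h.s.\ still acts on $V_\tau$ by $w_{\tau/\nu}$. Since $w_{\tau/\nu}w_\nu=w_{\tau/(1^k)}w_{(1^k)}$, we obtain
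\[
T_{(1^k)}(u)|_{z=0}=Cu^r\frac{w_\nu(u)}{w_{(1^k)}(u)}\sum_{a+b=k}\gamma_{ab}\,u^b\,\Theta_{ab}.
\]
Thus the $\Theta_{ab}$ lie in the span of the $\beta^\sigma$, and $T_{(1^k)}(u)\in\cA$.

Conversely, take a generic $u$ and points $x_i=ut^{j+i}$, $y_2,\ldots,y_n$ in the set $\{u,ut,\ldots,ut^{\ell-1}\}$. Proposition \ref{plucker} gives
\[
\sum_{i=0}^n(-1)^iF(x_0,\ldots,x_{i-1},x_{i+1},\ldots,x_n)\,F(x_i,y_2,\ldots,y_n)=0.
\]
By (\ref{FT}) the first factor is proportional to $T_{(1^{n-i})}(ut^j)$, and for $i=n$ it is a nonzero scalar. This relation lowers any exponent $j_i\geq n$ in $F(ut^{j_1},\ldots,ut^{j_n})$. If all exponents are less than $n$, the value is a scalar. By induction, all coordinates of $\phi(u^\ell)$ lie in $\cA$. Hence so do all $\beta^\sigma$. $\Box$

\medskip
We shall also need a vanishing property similar to that of quantum immanants \cite{Ok}.

\begin{lemma}\label{vanish}
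Let $\sigma\in P$ be a partition. On $V^{\otimes r}\otimes V_\nu$ one has $T_{\sigma^*}(-1)=0$ for all $z$, unless $\sigma\supset\nu$. The operator $T_{\nu^*}(-1)|_{z=0}$ is invertible.
\end{lemma}

{\em Proof.} Let $V_\tau$ be a summand of $V_\sigma^*\otimes V_\nu$. If $\tau_1>0$, then $\tau/\sigma^*$ contains the box $(1,1)$, and $w_{\tau/\sigma^*}(-1)=0$. If $\tau_1\leq0$, then $\tau^*$ is a partition and $V_\sigma$ is a summand of $V_\nu\otimes V_{\tau^*}$, so $\sigma\supset\nu$ by (b). The first assertion now follows from (\ref{fused}).

For $\sigma=\nu$ we have $|\tau|=0$, so only $\tau=0$ contributes. The contents $c$ of the boxes of $0/\nu^*$ satisfy $-\ell<-\hat\nu_1\leq c\leq-1$. Hence $w_{0/\nu^*}(-1)\neq0$, and $\Pi_{\nu^*,\nu}(-1)$ is a nonzero multiple of a cap followed by a cup. Applying $\langle\,\cdot\,\rangle$ to the cap and cup gives a tangle in which the strand $V_\nu$ crosses $V^{\otimes r}$ twice and does not cross itself. After straightening it is a pure braid, so it is invertible. $\Box$

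\section{Theta operators and rational curves}

In this section we prove theorem \ref{main} and describe the joint eigenvalues.

Put $N=\Hom(V_\mu,V^{\otimes r}\otimes V_\nu)$, and let $\cB$ be the commutative $\C$--algebra generated by the operators $\beta^\sigma$ on $N[z]=N\otimes\C[z_1,\ldots,z_r]$. By (b) and (\ref{beta}),
\begin{equation}\label{top}
\mbox{in $\cB$:}\quad\beta^\mu=\Delta_\mu^{-1},\qquad\beta^\sigma=0\mbox{ unless }\sigma\subset\mu.
\end{equation}
The formula for $T_0(u)$ shows that $\cB$ contains the ring $S$ of symmetric polynomials in $z_1,\ldots,z_r$. Let $K$ be the field of fractions of $S$.

By the Hecke relation and the Yang--Baxter equation, the formulas
\[
(s_i\Phi)(z)=\frac{z_{i+1}g_i-z_ig_i^{-1}}{qz_{i+1}-q^{-1}z_i}\,\Phi(\ldots,z_{i+1},z_i,\ldots),\qquad1\leq i<r,
\]
define a semilinear action of the symmetric group on $N\otimes\C(z)$. This action commutes with $\cB$, because of the usual exchange relation
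\[
(z_ig_i-z_{i+1}g_i^{-1})\,{\mathbb M}_W(\ldots,z_i,z_{i+1},\ldots)={\mathbb M}_W(\ldots,z_{i+1},z_i,\ldots)\,(z_ig_i-z_{i+1}g_i^{-1}).
\]
To check it, write $G_j=J_j^{-1}D_j$ in (\ref{jm}). Then $G_{i+1}=g_i^{-1}G_ig_i$, and $g_i$ commutes with $G_{i+1}G_i$ and with the other $G_j$. It remains to treat the term $z_{i+1}G_i+z_ig_i^{-1}G_ig_i$, for which the relation follows from $g_i-g_i^{-1}=q-q^{-1}$.

Let $\cM\subset N[z]$ be the $\cB$--module of invariant polynomial vectors. It is graded by the degree in $z$.

\begin{lemma}\label{module}
$\cM$ is a finitely generated reflexive $S$--module and a faithful $\cB$--module. The module $\cM\otimes_SK$ is free of rank one over $\cB\otimes_SK$.
\end{lemma}

{\em Proof.} After clearing denominators, $\cM$ is the kernel of a map of free $S$--modules of finite rank. So it is reflexive. Any invariant rational vector becomes polynomial after multiplication by a nonzero element of $S$. By Galois descent, $\cM\otimes_S\C(z)=N\otimes\C(z)$. In particular, $\cM$ is faithful.

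For the last assertion it suffices to find an element of $\cB$ with $\dim N$ distinct eigenvalues for some value of $z$. Such an element has a cyclic vector in $\cM\otimes_SK$, and generates its own centralizer. Put $z_i=\varepsilon^{-i}$ for $i\leq r$, and let $\varepsilon\to0$. If $|\sigma|=p+j$ with $0\leq j\leq r$, the unique leading term of (\ref{beta}) is the one with $I=\{1,\ldots,j\}\cup\{r+1,\ldots,m\}$. Identify $N$ with $\Hom(V_\mu,V_\nu\otimes V^{\otimes r})$ by means of $R_{V^{\otimes r},V_\nu}$. Since $R_{V^{\otimes r},V^{\otimes p}}=R_{V^{\otimes j},V^{\otimes p}}\,b_I$ and $e_\sigma$ is central, this term becomes a nonzero multiple of the projector onto the isotypic component of $V_\sigma$ in $V_\nu\otimes V^{\otimes j}$. These projectors are diagonal in the basis of paths from $\nu$ to $\mu$, and they distinguish the paths. So for small $\varepsilon$ a suitable linear combination of the $\beta^\sigma$ has simple spectrum. $\Box$

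\medskip
It follows that $\cB$ is finite and torsion--free over $S$. Thus every irreducible component of $\operatorname{Spec}\cB$ has dimension $r$.

Next we introduce three Schubert cells in $Gr=Gr(n,E)$. Put $a_j=-t^{n-1-j}$ for $0\leq j<\ell$; these points are distinct. Each cell consists of the subspaces which admit a basis $f_1,\ldots,f_n$ with the indicated property:
\begin{itemize}
\item[$\Omega_0$:] $f_i$ vanishes at $x=0$ to order exactly $\hat\lambda_i$;
\item[$\Omega_1$:] $f_i(a_j)=0$ for $j<\hat\nu_i$, and $f_i(a_j)\neq0$ for $j=\hat\nu_i$;
\item[$\Omega_\infty$:] the degree of $f_i$ is the residue of $\hat\mu_i$ modulo $\ell$.
\end{itemize}
Put $d=d(\mu)$ and $s_0=(-1)^\ell$. Let $\cZ$ be the scheme of maps $f:{\mathbb P}^1\to Gr$ of degree $d$ such that $f(s_0)\in\Omega_1$ and $f(\infty)\in\Omega_\infty$. In case (G) we have $d=0$ and $\cZ=\Omega_1\cap\Omega_\infty$.

\begin{lemma}\label{smooth}
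If $\cZ$ is nonempty, it is smooth and irreducible of dimension $r$.
\end{lemma}

{\em Proof} (compare \cite{BCMP}, Section 3). The scheme of all maps of degree $d$ is smooth and irreducible of dimension $\dim Gr+\ell d$ \cite{St}. Evaluation at $\infty$ makes it a homogeneous fibre bundle over $Gr$. The fibre is smooth, and it is connected because the stabilizer in $GL(E)$ of a point of $Gr$ is connected. Since $\dim\Omega_\infty=|\mu|-\ell d$, the maps with $f(\infty)\in\Omega_\infty$ form a smooth irreducible variety $\cZ'$ of dimension $|\mu|$.

The cells $\Omega_\infty$ and $\Omega_1$ are orbits of Borel subgroups $B_\infty$ and $B_1$ of $GL(E)$. These subgroups are opposite, since a nonzero polynomial of degree less than $j$ cannot vanish at $a_0,\ldots,a_{j-1}$. Hence there is a unipotent subgroup $U\subset B_\infty$, of dimension $\operatorname{codim}\Omega_1=|\nu|$, for which the action map $U\times\Omega_1\to Gr$ is an open embedding. As $\cZ'$ is stable under $B_\infty$, the action map $U\times\cZ\to\cZ'$ is an open embedding too. The lemma follows. $\Box$

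\medskip
We regard $N_{\lambda\nu}^\mu$ as a $\cB$--module by putting $z=0$. By lemma \ref{generate} the points of its support are the joint eigenvalues of the theta operators.

\begin{proposition}\label{local}
Let $y$ be a maximal ideal of $\cB$ in the support of $N_{\lambda\nu}^\mu$. The reduction $\phi_y$ of $\phi$ modulo $y$ defines a point of $\cZ$, with $\phi_y(0)\in\Omega_0$. The local ring of $\cZ$ at this point is isomorphic to $\cB_y$. In particular, $\cB_y$ is regular.
\end{proposition}

{\em Proof.} By (\ref{top}) the polynomial $\phi(s)$ has degree $d$. If $\sigma\subset\mu$ and $d(\sigma)=d$, then $\hat\sigma_j$ and $\hat\mu_j$ have the same quotient on division by $\ell$, so the residue of $\hat\sigma_j$ is at most that of $\hat\mu_j$. Thus the leading coefficient of $\phi$ satisfies the linear equations of the closure of $\Omega_\infty$, and its coordinate at $x^{[\mu]}$ is invertible.

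By (\ref{FT}), the coordinates of $\phi(s_0)$ with respect to the evaluations at the points $a_j$ are
\[
F(a_{\hat\sigma_1},\ldots,a_{\hat\sigma_n})=\pm q^{-(n-1)|\sigma|}\,T_{\sigma^*}(-1),
\]
where $\sigma$ runs over the partitions with $\hat\sigma_1<\ell$. By lemma \ref{vanish} they vanish unless $\sigma\supset\nu$, and the coordinate with $\sigma=\nu$ is invertible in $\cB_y$. These are the conditions which define $\Omega_1$ in $Gr$. Similarly, (\ref{zero}) and $d(\lambda)=0$ show that $\phi_y(0)$ is nonzero and satisfies the conditions which define $\Omega_0$.

Let $s\neq0,s_0$ in case (R), and choose $u$ with $u^\ell=s$. Then $T_0(u)|_{z=0}=u^r\prod_j(t^{-c_j}+u)\neq0$, so $\phi_y(s)\neq0$. In case (G) the vector $\phi_y$ is constant. Thus in both cases $\phi_y$, viewed as a section of $\Lambda^nE\otimes{\mathcal O}(d)$, has no zeros on ${\mathbb P}^1$. By proposition \ref{plucker}, $\phi$ defines a family of maps ${\mathbb P}^1\to Gr$ of degree $d$ over $\operatorname{Spec}\cB_y$. We have seen that it satisfies the conditions at $s_0$ and $\infty$.

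We obtain a local homomorphism ${\mathcal O}_{\cZ,\phi_y}\to\cB_y$. The coefficients of the Pl\"ucker vector of a map $f\in\cZ$, normalized by $\beta^\mu=\Delta_\mu^{-1}$, are regular functions on $\cZ$, and every generator $\beta^\sigma$ of $\cB$ is the pullback of one of them. So the homomorphism is surjective. Its source is a domain of dimension $r$ by lemma \ref{smooth}, and its target has dimension $r$. Hence it is an isomorphism. $\Box$

\medskip
{\em Proof of theorem \ref{main}.} Let $y$ be as in proposition \ref{local}. We first show that $\cM_y$ is free of rank one over $\cB_y$. Let ${\mathfrak q}\subset y$ be a prime ideal. Since $\cB$ is equidimensional and finite over $S$, the ideal ${\mathfrak q}\cap S$ has the same height $h$ as $\mathfrak q$. It contains an $S$--regular sequence of length $\min(2,h)$, and this sequence is regular on the reflexive $S$--module $\cM$. Therefore $\operatorname{depth}\cM_{\mathfrak q}\geq\min(2,h)$. Over the regular ring $\cB_y$ this means that $\cM_y$ is reflexive (\cite{BH}, Proposition 1.4.1). By lemma \ref{module} it has rank one. A regular local ring is factorial, so $\cM_y$ is free.

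Next we obtain the multiplicity space as a quotient. We have
\[
N=\bigoplus_\alpha H_\alpha\otimes N_{\alpha\nu}^\mu,\qquad H_\alpha=\Hom(V_\alpha,V^{\otimes r}).
\]
The braidings $g_1,\ldots,g_{r-1}$ act on the first factors, and the operators $\beta^\sigma|_{z=0}$ act on the second factors. Hence, as a graded vector space, $\cM=\bigoplus_\alpha\cM(\alpha)\otimes N_{\alpha\nu}^\mu$, where $\cM(\alpha)\subset H_\alpha[z]$ is the space of invariant vectors. By Galois descent $\cM(\lambda)\neq0$.

The subspaces $\cM^{\geq j}$ spanned by the components of degree at least $j$ are $\cB$--submodules. On their successive quotients $\beta^\sigma$ acts through its constant term, so that
\begin{equation}\label{layers}
\cM^{\geq j}/\cM^{\geq j+1}=\bigoplus_\alpha\cM(\alpha)^j\otimes N_{\alpha\nu}^\mu
\end{equation}
as $\cB$--modules. By (\ref{zero}) the element $\beta^\lambda$ lies outside $y$ and annihilates the summands with $\alpha\neq\lambda$. So these summands disappear after localization at $y$. Let $j$ be the least degree with $\cM(\lambda)^j\neq0$. Then $\cM_y=(\cM^{\geq j})_y$, and this cyclic module maps onto $(N_{\lambda\nu}^\mu)_y$.

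Thus every localization of the finite--dimensional module $N_{\lambda\nu}^\mu$ is cyclic, and so the module itself is cyclic. By lemma \ref{generate} it is a faithful cyclic module over the commutative algebra $\cA$. Hence it is free of rank one.

It remains to prove that it is self--dual. In the standard basis the matrix of $R_{V,V}$ is symmetric, and the quantum trace is the ordinary trace with a diagonal weight. So transposition is an anti--automorphism of $\End(V^{\otimes m})$ which fixes the $g_i$ and commutes with partial quantum traces. In case (R) it preserves negligible morphisms, and is therefore defined in $\cC$. It exchanges $R_{W,X}$ and $R_{X,W}$ for tensor powers $W,X$ of $V$, and it fixes $A_k$ and the $J_j$. Hence it fixes the operators $\Theta_{ab}$ on $V^{\otimes r}\otimes V^{\otimes p}$.

By (b) the projector attached to a path is a polynomial in the $J_j$, since the boxes which can be added to a given weight have distinct values of $t^c$. Choose such projectors $\pi_\lambda$ and $\pi_\nu$ for paths ending at $\lambda$ and $\nu$. The idempotent $e=e_\mu(\pi_\lambda\otimes\pi_\nu)$ is fixed by transposition, and $e\End(V^{\otimes m})e=\End(N_{\lambda\nu}^\mu)$. We get an anti--automorphism of $\End(N_{\lambda\nu}^\mu)$ which is the identity on $\cA$. Any anti--automorphism of a matrix algebra is the adjoint with respect to a nondegenerate bilinear form. So $N_{\lambda\nu}^\mu$ is isomorphic to its dual as an $\cA$--module.

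Finally, the joint eigenspace attached to a maximal ideal $\mathfrak m$ of $\cA$ is dual to the quotient of $(N_{\lambda\nu}^\mu)^*\cong\cA$ by $\mathfrak m$, so it is a line. $\Box$

\medskip
The same argument determines the spectrum.

\begin{theorem}\label{spectrum}
Let $N_{\lambda\nu}^\mu\neq0$ and $\lambda_n=\nu_n=0$. The correspondence $y\mapsto\phi_y$ is a bijection from the set of joint eigenvalues of the theta operators on $N_{\lambda\nu}^\mu$ onto the set of maps $f:{\mathbb P}^1\to Gr$ of degree $d$ such that
\[
f(0)\in\Omega_0,\qquad f(s_0)\in\Omega_1,\qquad f(\infty)\in\Omega_\infty.
\]
In case (G) this set is $\Omega_0\cap\Omega_1\cap\Omega_\infty$.
\end{theorem}

{\em Proof.} The correspondence is injective, since the normalized coefficients of $\phi_y$ are the values of the generators of $\cB$. Both $\cZ$ and $\operatorname{Spec}\cB$ lie in the affine space of normalized Pl\"ucker vectors, and $\operatorname{Spec}\cB$ is closed there. By proposition \ref{local} its equations vanish on a nonempty open subset of $\cZ$. Since $\cZ$ is irreducible, every $f\in\cZ$ is the reduction of $\phi$ modulo some maximal ideal $y$ of $\cB$.

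Suppose that $f(0)\in\Omega_0$. Near $s=0$ write $\phi_y(s)=f_1(s)\wedge\ldots\wedge f_n(s)$, where $f_i(s)\in E[[s]]$ and $f_i(0)$ has order $\hat\lambda_i$ at $x=0$. In case (G) take the $f_i$ constant. Substituting $s=x^\ell$ gives series $\tilde f_i(x)$ of order $\hat\lambda_i$, and modulo $y$
\[
u^{n(n-1)/2}\,T_0(u)=\det\big(\tilde f_i(ut^{n-j})\big).
\]
Hence $T_0(u)$ is divisible by $u^r$ modulo $y$. This means that $y$ contains the ideal $S_+\subset S$ of polynomials without constant term. Since $\cM$ is finitely generated and faithful, $y$ lies in the support of the finite--dimensional module $\cM/S_+\cM$. By (\ref{layers}) it lies in the support of some $N_{\alpha\nu}^\mu$. The condition $f(0)\in\Omega_0$ gives $\beta^\lambda\notin y$, so $\alpha=\lambda$ by (\ref{zero}). $\Box$

\section{Theta operators and complete sets of labels}

In this section we apply theorem \ref{main} to the two situations described in the Introduction.

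For positive $q$ the modules $V_\kappa$ are unitary for the compact real form, and $N_{\lambda\nu}^\mu$ is a Hilbert space.

\begin{corollary}\label{real}
Let $q>0$, $q\neq1$. The $(n-1)(n-2)/2$ operators $\Theta_{ab}$ with $a,b\geq1$ and $a+b<n$ are self--adjoint and have simple joint spectrum on every $N_{\lambda\nu}^\mu$. Together with the Casimir operators, they split $V_\lambda\otimes V_\nu$ into an orthogonal sum of irreducible modules with distinct joint eigenvalues.
\end{corollary}

{\em Proof.} In the standard orthonormal basis of $V^{\otimes m}$ the operators $\Theta_{ab}$ and the idempotent $e$ from the proof of theorem \ref{main} are real symmetric matrices. So the $\Theta_{ab}$ are commuting self--adjoint operators on $N_{\lambda\nu}^\mu$. Their joint eigenspaces are lines by theorem \ref{main}. $\Box$

\medskip
Now let $q=e^{\pi i/\ell}$, $\ell>n$. Let ${\mathcal V}(\Sigma)$ be the state space of a closed oriented surface $\Sigma$ of genus $g\geq2$ in the $SU(n)$ theory of level $\ell-n$. Coloured ribbon graphs in $\Sigma\times[0,1]$ act on this space \cite{Tu}. Fix a pants decomposition of $\Sigma$, an orientation of each cutting curve, and an order of the boundary components of each pair of pants. Consider the cutting curves coloured by $V_{(1^k)}$, $1\leq k<n$, and the theta webs with $a,b\geq1$, $a+b<n$ in each pair of pants. Their total number is
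\[
(3g-3)(n-1)+(2g-2)\frac{(n-1)(n-2)}2=(g-1)(n^2-1),
\]
which is half the dimension of the moduli space of flat connections on $\Sigma$.

\begin{corollary}\label{wrt}
For every $n$ and every level these $(g-1)(n^2-1)$ operators commute on ${\mathcal V}(\Sigma)$. The space ${\mathcal V}(\Sigma)$ is the regular representation of the algebra which they generate, and their joint eigenspaces are one--dimensional.
\end{corollary}

{\em Proof.} The space ${\mathcal V}(\Sigma)$ is a direct sum over the colourings of the cutting curves. Each summand is the tensor product of the multiplicity spaces of the pairs of pants \cite{BK,Tu}. If a curve has colour $\sigma$, then by (c) the loops along it act by the values of the fundamental characters of $SU(n)$ at $\exp(2\pi i(\sigma+\rho)/\ell)$. Here $\rho$ is the Weyl vector, and $\sigma$ is viewed as a weight of ${\mathfrak{sl}}_n$. The points $(\sigma+\rho)/\ell$ lie in the fundamental alcove, so these values determine $\sigma$. Hence the loops generate the projectors onto the summands. A theta web preserves each summand and acts on one tensor factor, by a nonzero multiple of $\Theta_{ab}$. The algebra in question is therefore a direct product of tensor products of algebras $\cA$. By theorem \ref{main}, ${\mathcal V}(\Sigma)$ and its dual are free of rank one over it. $\Box$

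\begin{remark}
For $|q|=1$ the adjoint of a theta operator corresponds to the web with reversed orientation, so the proof of corollary \ref{real} does not apply. We do not know whether Jordan blocks can occur in corollary \ref{wrt}. By theorems \ref{main} and \ref{spectrum}, they are absent from $N_{\lambda\nu}^\mu$ exactly when the number of curves in theorem \ref{spectrum} equals $\dim N_{\lambda\nu}^\mu$.
\end{remark}

\section*{Appendix\\ Quadratic identities for transfer matrices}

Here we prove proposition \ref{plucker}. All parameters $z_1,\ldots,z_m$ are again independent. We start with case (G).

Let $\mathcal Y$ be the $q$--Yangian of ${\mathfrak{gl}}_n$, that is, the subalgebra of the quantum loop algebra generated by the coefficients of one of its two $L$--operators, $L(v)$, and by the inverses of the diagonal entries of $L(0)$. For a $\mathcal Y$--module $W$ we view $L_W(v)$ as a map $W\otimes V\to V\otimes W$, so that $L_{W\otimes W'}=(L_W\otimes1)(1\otimes L_{W'})$. The evaluation module $V_\kappa[u]$, $u\neq0$, is the space $V_\kappa$ with
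\[
L(v)=R_{V,V_\kappa}^{-1}+uv\,R_{V_\kappa,V}.
\]
We only consider subquotients of tensor products of evaluation modules. Let $Q_k(v)$ be the leading principal quantum minor of $L(v)$ of size $k$. We use the basic properties of $q$--characters, in the following form.

\begin{theorem}[\cite{FR,FM,HM}]\label{qchar}
The coefficients of $Q_1(v),\ldots,Q_n(v)$ commute. Assigning to a module the formal sum of their joint generalized eigenvalues defines an injective ring homomorphism $\chi$ from the Grothendieck ring to the group ring of $(\C[[v]]^\times)^n$. On $V_\kappa[u]$ the minors are diagonal in the Gelfand--Tsetlin basis, and the eigenvalue of $Q_k(v)$ on the pattern $(\kappa_{ki})$ is
\[
q^{-k(k-1)/2}\prod_{i=1}^k\big(q^{-h_{ki}}+uv\,q^{h_{ki}}\big),\qquad h_{ki}=\kappa_{ki}-i+1.
\]
\end{theorem}

\begin{lemma}\label{det}
For fixed $u$ the classes of the modules $V_\kappa[u]$, where $\kappa$ is a partition, indexed by the sets $\{\hat\kappa_1,\ldots,\hat\kappa_n\}$, satisfy the Pl\"ucker relations in the Grothendieck ring.
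\end{lemma}

{\em Proof.} Let $\xi_k(h)$ be the group element whose $k$--th component is $q^{-h}+uvq^h$ and whose other components are $1$. For $h\geq1-n$ define
\[
\Xi_k^k(h)=\xi_k(h),\qquad\Xi_j^k(h)=\xi_k(h)\sum_{h'=1-n}^h\Xi_j^{k-1}(h'),\quad j<k.
\]
Let $h_1>\ldots>h_k$. Taking the factors $\xi_k(h_i)$ out of the rows and subtracting consecutive rows, we get
\[
\det\big(\Xi_j^k(h_i)\big)=\prod_{i=1}^k\xi_k(h_i)\sum_{h_i\geq h_i'>h_{i+1}}\det\big(\Xi_j^{k-1}(h_i')\big).
\]
The inequalities under the sum are the interlacing conditions for Gelfand--Tsetlin patterns. By induction, $\chi(V_\kappa[u])$ equals $\det(\Xi_j^n(\hat\kappa_i-n+1))$ up to a factor independent of $\kappa$. These are the maximal minors of one matrix over a commutative ring, and $\chi$ is injective. $\Box$

\medskip
{\em Proof of proposition \ref{plucker}.} Let $L_j(v)$ carry a module $W$ across the $j$--th factor of $X=V^{\otimes m}$. Put
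\[
{\mathbb L}_W=L_m(z_m^{-1})\cdots L_1(z_1^{-1}),\qquad
{\mathcal T}_W=\tr_W\big(L_1(0)^{-1}\cdots L_m(0)^{-1}\,{\mathbb L}_W\big).
\]
The weight in the quantum trace is a Laurent monomial in the diagonal entries of $L(0)$. So each matrix entry of ${\mathcal T}_W$ is the trace on $W$ of an element of $\mathcal Y$, and ${\mathcal T}_W$ is additive in exact sequences. For $W=V_\kappa[u]$ we have ${\mathcal T}_W=T_\kappa(u)/(z_1\cdots z_m)$, which is a morphism in $\cC$. For evaluation modules $W$ and $W'$, taking first the trace over $W$ gives
\[
{\mathcal T}_{W\otimes W'}=\tr_{W'}\big(R_{X,W'}\,({\mathcal T}_W\otimes1)\,{\mathbb L}_{W'}\big)={\mathcal T}_W{\mathcal T}_{W'},
\]
by naturality of the braiding. Hence every homogeneous quadratic relation between the classes of evaluation modules holds for the transfer matrices.

The Grothendieck ring is commutative by theorem \ref{qchar}, so all $T_\kappa(u)$ commute. By lemma \ref{det} they satisfy the Pl\"ucker relations for fixed $u$. The scalar factors in (\ref{FT}) contribute equally to all terms of such a relation. So the coordinates $F(ut^{j_1},\ldots,ut^{j_n})$, $0\leq j_i<\ell$, of $\phi(u^\ell)$ satisfy the Pl\"ucker relations. This proves the proposition in case (G).

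For case (R) we use the identity
\[
\prod_{i=1}^n(1+xt^{\hat\sigma_i})=\prod_{i=1}^n(1+xt^{n-i})\prod_{(i,j)\in\sigma/0}\frac{1+xt^{n+j-i}}{1+xt^{n-1+j-i}}.
\]
Expanding it in $x$ and using (b) and (c), we see that for a partition $\kappa$ the operator $\tr_{V_\kappa}M_{V_\kappa,V^{\otimes k}}$ is a polynomial in $J_1,\ldots,J_k$ with coefficients in ${\mathbb Z}[q,q^{-1}]$. The same polynomial serves in both cases. By (\ref{loops}), $T_\kappa(u)$ is then given in both cases by one expression in the $g_i^{\pm1}$ with coefficients in ${\mathbb Z}[q^{\pm1},u,z_1,\ldots,z_m]$. The relations just proved are thus identities between matrices with Laurent polynomial entries. They remain valid at a root of unity, and hence modulo negligible morphisms. The partitions with $\hat\kappa_1<\ell$ lie in $P$ and give all coordinates of $\phi(u^\ell)$. This proves the proposition in case (R). $\Box$

\end{document}
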